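# Infinite Dynamical Exponent of the Random Potts Chain at Any Disorder Strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the self-dual $q$-state Potts model with layered randomness, the lattice form of the random Potts chain. For every integer $q\ge2$ and every nonzero amount of disorder, we prove that the correlation length along a strip of width $L$ almost surely grows faster than any power of $L$. The dynamical exponent is thus infinite for all $q$, and no fixed point with finite anisotropy exists at weak or intermediate disorder. The average autocorrelation on a cylinder is shown to decay more slowly than any power. The main tool is a new inequality between the end-to-end susceptibility of a strip and that of its dual.

## I. Introduction

Quenched disorder is a relevant perturbation of the two-dimensional Potts model, by the Harris criterion [1] when the pure transition is continuous, and by rounding [2] when it is of first order. Its effect is strongest when it is constant along one direction, as in the McCoy–Wu model [3]. That direction then plays the role of the imaginary time of a random quantum chain.

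For $q=2$, Fisher [4] found an infinite-randomness fixed point. It has magnetization exponents $x_b=(3-\sqrt5)/4$ and $x_1=1/2$, and time scales grow as $\ln\xi\sim\sqrt L$, so that the dynamical exponent $z$ is infinite. Senthil and Majumdar [5] extended his decimation to all $q$. They stressed that the method requires strong randomness, and left the weak-disorder case as a conjecture. Carlon, Chatelain and Berche [6] supported the conjecture numerically for $q\le6$, with exponents obtained from strips of width $L\le16$ and autocorrelations from $L\le48$.

A competing scenario was proposed later. Between the pure and the infinite-randomness regimes there may be a line of conventional fixed points, with finite $z$ and disorder-dependent exponents. Such lines were reported for clock and Ashkin–Teller chains [7] and for layered percolation [8], which is the case $q=1$. They are not expected for $q\ge2$, but the reason given rests on the decimation rules themselves [8,9]. We know of no published proof for $q\ge3$.

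In this paper we exclude this scenario for the model of Ref. [6], for all integers $q\ge2$ and all disorder strengths. The proof uses no small parameter and no scaling assumption, and it treats $q\le4$ and $q>4$ together. It establishes the $q$-independence of $z$. It does not determine $x_b$ or $x_1$.

The model and the results are stated in Sec. II. Section III contains the duality inequality. The dynamical exponent is treated in Sec. IV and the autocorrelation in Sec. V. Section VI concludes.

## II. Model and methods

### A. Model and results

The Hamiltonian is

$$-\beta\mathcal H=\sum_lK_l\sum_n\left[\delta_{\sigma_{l,n},\sigma_{l+1,n}}+\delta_{\sigma_{l,n},\sigma_{l,n+1}}\right].\tag{1}$$

The weights $v_l=e^{K_l}-1\in(0,\infty)$ are independent and identically distributed. We assume that **$v_l$ is not constant and has the same law as $q/v_l$**. This includes the critical binary distribution of Ref. [6], with $v_1v_2=q$ and any ratio $K_1/K_2\ne1$. Disorder probabilities are written $\mathcal P$, and averages $[\,\cdot\,]_{\rm av}$.

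Let $\xi_L$ be the correlation length along an infinite strip of $L$ layers with free edges. A finite dynamical exponent means $\xi_L\sim L^z$.

**Theorem 1.** *Let $q\ge2$ be an integer. For all $z,\varepsilon>0$ and all large $L$,*

$$\mathcal P(\xi_L\le L^z)\le\exp(-L^{1-\varepsilon}).$$

*In particular $\ln\xi_L/\ln L\to\infty$ almost surely.*

For even $N$, let $G_N=[\langle\delta_{\sigma_{0,0},\sigma_{0,N/2}}\rangle-1/q]_{\rm av}$ on the cylinder $\mathbb Z\times\mathbb Z_N$, obtained as a limit with free edges.

**Theorem 2.** *Let $q\ge2$ be an integer. For every $\varepsilon>0$, $G_N\ge N^{-\varepsilon}$ for all large $N$.*

### B. Random-cluster representation

A set $\omega$ of open edges has weight $q^{k(\omega)}\prod_{e\in\omega}v_e$, where $k(\omega)$ counts clusters. The measure is written $\phi$, and $\langle\delta_{\sigma_u,\sigma_w}\rangle-1/q=(1-1/q)\,\phi(u\leftrightarrow w)$. We use the following standard facts [10].

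- The FKG inequality holds.
- Increasing events become more likely when weights are raised or boundary vertices are wired together.
- Conditioning on the edges outside a region induces a boundary wiring on it.
- Changing the wiring of $j$ vertices changes probabilities by a factor at most $q^j$.

The *cell* $(l,n)$ consists of the two edges from $(l,n)$ to $(l+1,n)$ and to $(l,n+1)$. A *word* is a sequence $S=(v_a,\dots,v_b)$ of consecutive weights, of length $|S|$. The *box* $S\times[n,n')$ is the corresponding rectangle of cells. A box has an open vertical (horizontal) crossing exactly when it has no dual horizontal (vertical) crossing. An open vertical crossing is called a *wall*.

Free boundary conditions are denoted $\phi^0$, and $\phi^1_S$ is the measure on the infinite strip with both sides wired together. Duality followed by a half-turn maps cells to cells and exchanges these two boundary conditions. It replaces $S$ by $S^*=(q/v_b,\dots,q/v_a)$, which has the same law as $S$.

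The correlation length is defined by

$$1/\xi(S)=-\lim_{n\to\infty} n^{-1}\ln\phi_S^0\big((l,0)\leftrightarrow(l,n)\big).$$

By FKG the limit exists, does not depend on $l$, and the connection probability is at most $e^{-n/\xi}$ for every $n$. Reflection about row $n$ gives the same bound between two different columns. Hence

$$\phi^0_S\big(S\times[0,n)\text{ contains a wall}\big)\le|S|^2e^{-n/\xi(S)}.\tag{2}$$

The length $\xi(S)$ increases when weights are raised or the word is extended.

Suppose $|S|\le\ell$, $\xi(S^*)\le\ell^z$ and $n\ge\ell^{z+2}$. Take the box $S\times[0,n)$ with wired sides and any boundary condition at the top and bottom. The dual of Eq. (2) gives, for large $\ell$,

$$\phi(\text{dual vertical crossing})\le q^{2\ell+2}\ell^2e^{-\ell^2}\le e^{-\ell}.\tag{3}$$

## III. Duality inequality

### A. Two replicas

Consider a Potts ferromagnet on a finite graph. Single out two colours, $+$ and $-$. Put $\epsilon_u=\pm1$ if the spin at $u$ has one of them, and $\epsilon_u=0$ otherwise. Some vertices may be restricted to these two colours.

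Take an independent, primed replica with the same couplings, except that $+$ and $-$ are exchanged across a set of edges called the *seam*. The next lemma follows the duplication method of Ginibre [11] and Lebowitz [12].

**Lemma 1.** *Every product of factors $\epsilon_u\pm\epsilon'_u$ has nonnegative expectation.*

*Proof.* Give each vertex a label $\theta_u\in\mathbb Z_{q-2}$, which specifies the colour when $\epsilon_u=0$ and is a dummy variable otherwise. For $q=2$ it is omitted. The a priori measure is the product of an even measure on $\epsilon_u$ and the uniform measure on $\theta_u$. With $\bar n=1-\epsilon^2$ and $\delta=\delta_{\theta_u,\theta_w}$,

$$\delta_{\sigma_u,\sigma_w}=\tfrac12(\epsilon_u\epsilon_w+\epsilon_u^2\epsilon_w^2)+\bar n_u\bar n_w\,\delta .$$

On the seam, the term $\epsilon'_u\epsilon'_w$ of the primed replica changes sign.

Set $\alpha=\epsilon+\epsilon'$, $\gamma=\epsilon-\epsilon'$ and $g=\bar n+\bar n'\ge0$. Then $\epsilon_u\epsilon_w\pm\epsilon'_u\epsilon'_w$ and $\epsilon_u^2\epsilon_w^2+\epsilon_u'^2\epsilon_w'^2$ are polynomials in $\alpha,\gamma$ with nonnegative coefficients. Moreover,

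$$\bar n_u\bar n_w\delta+\bar n'_u\bar n'_w\delta'=\tfrac14(g_ug_w+\alpha_u\gamma_u\alpha_w\gamma_w)(\delta'+\delta)+\tfrac14(g_u\alpha_w\gamma_w+\alpha_u\gamma_ug_w)(\delta'-\delta).$$

Expand the Boltzmann factor of the two replicas. Each term factorizes into single-site averages of $\alpha^i\gamma^jg^k$ and one average of a product of factors $\delta'\pm\delta$.

A single-site average vanishes by symmetry unless $i$ and $j$ are even, and it is then nonnegative. The last average is nonnegative by Ginibre's inequality [11]. That inequality states that $\sum_{\theta,\theta'}\prod_i[f_i(\theta')\pm f_i(\theta)]\ge0$ for real positive definite functions $f_i$ on a finite abelian group. ∎

### B. End-to-end susceptibilities

Take a weighted planar graph in an annulus, invariant under a rotation of order $N$. Let $s_0,\dots,s_{N-1}$ be vertices in cyclic order on one boundary and $r_0,\dots,r_{N-1}$ on the other. The rotation shifts their indices by one.

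Let $\phi^{\rm sep}$ be the random-cluster measure of the graph, and $\phi^{\rm join}$ the measure with all $2N$ marked vertices wired together. A *gap* is the part of a boundary between two consecutive marked vertices. Let $D_{ij}$ be the event that a dual path joins gap $i$ of the first boundary to gap $j$ of the second. Define

$$\chi=\sum_j\phi^{\rm sep}(s_0\leftrightarrow r_j),\qquad\chi^*=\sum_j\phi^{\rm join}(D_{0j}).$$

**Proposition 2.** *For every integer $q\ge2$,* $\ \chi\chi^*\le1$.

For example, let the graph consist only of edges $s_ir_i$ of weight $v$. Then $\chi\chi^*\to(v+2)/(v+q)$ as $N\to\infty$. So the bound is sharp at $q=2$ and fails for $q<2$.

*Proof.* We may assume $\chi>0$. Restrict the marked vertices to the colours $\pm$, and write $s_i,r_i$ also for their spins. Add a ring of bonds $s_is_{i+1}$, with weight $x\le1$ for each violated bond. Add a similar ring for the $r_i$, with weight $y\le1$.

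In the primed replica, let the seam run across the annulus and cut one bond of each ring. Extend $s'_j$ to all integers by $s'_{j+N}=-s'_j$. Then $c(k)=\langle s'_js'_{j+k}\rangle'$ does not depend on $j$, and $c(0)=1$, $c(N)=-1$.

Put $R=\sum_jr_j$ and $Y=R\sum_js_j$. The correlation $\langle Rs_j\rangle=\langle Y\rangle/N$ is positive and independent of $j$. For $0\le k<N$, Lemma 1 gives

$$\big\langle R\,(s_{-k}+s'_{-k})(s_0-s'_0)(s_1+s'_1)\big\rangle\ge0 .$$

Terms that are odd in either replica vanish, so

$$\langle R\,s_{-k}s_0s_1\rangle\ge\frac{\langle Y\rangle}N\,\big[c(1)+c(k)-c(k+1)\big].$$

The sum over $k$ telescopes, and gives $\langle Ys_0s_1\rangle/\langle Y\rangle\ge c(1)+2/N$. If $\kappa$ is the number of violated bonds on the first ring, this reads

$$\langle Y\kappa\rangle/\langle Y\rangle\le\langle\kappa\rangle'-1.\tag{4}$$

Let $Z$ and $Z'$ be the two partition functions. Equation (4) says that

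$$W(x,y)=xy\,Z\langle Y\rangle/Z'$$

is nonincreasing in $x$. The same argument shows that it is nonincreasing in $y$.

At $x=y=1$ we have $Z'\le Z$, since the seam can only reduce the number of colourings of a cluster. The restriction to two colours multiplies $\phi^{\rm sep}$ by $(2/q)^{k_0}$, where $k_0$ counts the clusters containing a marked vertex. This factor is increasing, so FKG gives $\langle Y\rangle\ge N\chi$. Thus $W(1,1)\ge N\chi$.

Now let $x,y\to0$, and let $Z_{++}$ be the partition function with all marked spins equal to $+$. The limit of $Z\langle Y\rangle$ is at most $2N^2Z_{++}$.

The limit of $Z'/xy$ counts configurations with exactly one violated bond on each ring. If $\omega\in D_{ij}$, move the seam onto the dual path, so that it cuts no open edge. Colouring all marked vertices $+$, or all $-$, then violates exactly the ring bonds at gaps $i$ and $j$. Each choice gives $\omega$ the weight it has in $Z_{++}$. Therefore $\lim Z'/xy\ge2NZ_{++}\chi^*$.

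Altogether $N\chi\le W(1,1)\le W(0^+,0^+)\le N/\chi^*$. ∎

## IV. Dynamical exponent

The proof of Theorem 1 is an argument about rare ordered regions, in the spirit of Griffiths [13]. Each class of regions has a *price*: the logarithm of its probability divided by the logarithm of its flip rate.

Proposition 2 implies that, half of the time, a typical stretch of any length between two such regions does not raise their joint flip rate. Long stretches can then be inserted freely, and the choice of their lengths lowers the price. If $z$ were finite, the price could always be lowered by a fixed amount, which is impossible.

### A. Ordered families

An *ordered family* with parameters $(t,\mu)$ is an increasing measurable set $\mathcal F$ of words of a common length $n$, such that the following hold for all $A,A'\in\mathcal F$.

**(H)** Under $\phi^0$ on $A\times[-t,3t)$, a dual horizontal crossing of $A\times[0,2t)$ has probability at most $\mu$.

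**(V)** For $W=A$ and $W=AA'$, under $\phi^0$ on $W\times[0,t)$, a dual vertical crossing has probability at most $\mu$.

By monotonicity, both bounds hold conditionally on any configuration outside the box carrying the measure. The *price* of $\mathcal F$ is $\ln\mathcal P(\mathcal F)/\ln\mu\ge0$.

Call an integer $i$ *bad* for $A$ if $A\times[it,(i+2)t)$ has a dual horizontal crossing, or $A\times[it,(i+1)t)$ has a dual vertical crossing. Given the edges outside the *buffer* $A\times[(i-1)t,(i+3)t)$, this has probability at most $2\mu$.

A path that crosses no window $[it,(i+1)t)$ vertically lies within two consecutive windows. Hence

$$\text{if no index in }[i,j)\text{ is bad, then }A\times[it,jt)\text{ contains a wall.}\tag{5}$$

**Lemma 3.** *Let $\mu\le(4m+4)^{-m-1}$, and put $\tau=4(m+1)t$ and $\nu=[16(m+1)\mu]^m$. The set $\mathcal F^m$ of concatenations of $m$ members is an ordered family with parameters $(\tau,\nu)$. Moreover, (V) holds with $(\tau,\mu^m)$ for every concatenation of at most $2m+2$ members.*

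*Proof.* Let $W$ consist of $j\le2m+2$ members. A dual vertical crossing of $W\times[0,t)$ either crosses a member horizontally or stays within two adjacent members. Given the edges outside $W\times[-t,3t)$, its probability is thus at most $2j\mu$. The height $\tau$ contains $m+1$ disjoint such boxes, and $(2j\mu)^{m+1}\le\mu^m$.

For (H), Eq. (5) shows that each of the $m$ members needs a bad index among $2\tau/t$ values. This has probability at most $(4\mu\tau/t)^m=\nu$. ∎

Let $p_*$ be the infimum of those $p$ for which there are ordered families with arbitrarily small $\mu$ and price at most $p$.

**Lemma 4.** *The number $p_*$ is finite. For each $p>p_*$ there is a sequence of ordered families of price at most $p$, with $\mu_j\to0$, $\mu_{j+1}\ge\mu_j^2$ and $n_jt_j=O(|\ln\mu_j|^5)$.*

*Proof.* Start from a family with $\mu_0<48^{-2}$ and apply Lemma 3 repeatedly with $m=2$. Then

$$48^2\mu_j=(48^2\mu_0)^{2^j},\qquad n_jt_j=24^jn_0t_0 ,$$

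and all prices are at most $\ln\mathcal P(\mathcal F_0)/\ln(48^2\mu_0)$. Taking $\mu_0$ small gives the second claim. For the first claim, it suffices to find one family with $\mu<48^{-2}$ and positive probability.

Choose $v_+>\sqrt q$ with $\mathcal P(v_l\ge v_+)>0$, and take the words of length $n$ whose letters are all at least $v_+$. In the homogeneous model with weight $v_+$ and free boundary conditions, a dual path from the centre of a square of radius $w$ to its boundary has probability at most $e^{-c'w}$. This is the dual form of exponential decay under wired boundary conditions below the self-dual point [14,15].

Put $w=\lceil\sqrt n\rceil$ and consider $W\times[0,4w)$, with $|W|\le2n$. With probability at least $e^{-cw}$, the edges of the middle row within distance $2w$ of either side are all open. With probability at least $1-2ne^{-c'w}\ge1/2$, no dual path of radius $w$ starts from the rest of that row. By FKG, there is no dual vertical crossing with probability at least $e^{-cw}/2$.

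So for $t=4w\lceil e^{2cw}\rceil$, the probability in (V) tends to zero as $n\to\infty$. The probability in (H) is at most $2te^{-c'n/3}$, which also tends to zero. ∎

### B. Transmission through a typical region

Fix $m$ and a family $\mathcal F$ whose $\mu$ is small enough, depending on $m$. Take $\tau$ and $\nu$ from Lemma 3. A word of $\mathcal F^m$ is a *core*, and a word of $\mathcal F^{m+1}$ is a *post*.

Let $C$ and $C'$ be the first and the last $mn$ letters of a word $S$. Define the *holes*

$$H_i=C\times[(i-3)\tau,(i+4)\tau),\qquad H'_i=C'\times[(i-3)\tau,(i+4)\tau).$$

Let $Q_S(d)$ be the probability under $\phi^1_S$, given that all edges of $H_0$ and $H'_d$ are closed, that a dual path joins these two holes. The *transmission* of $S$ is

$$X(S)=\sum_{d\in\mathbb Z}Q_S(d).$$

It is a decreasing function of the weights.

If $S=CC'$ consists of two cores, the path must cross the $|d|-7$ windows between the holes. Then (V) gives $X(S)\le20$. The next lemma treats cores that are arbitrarily far apart.

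**Lemma 5.** *Let $S=ABA'$, where the three words are independent, $A$ and $A'$ are conditioned to be posts, and $B$ is an unconditioned word of any given length. Then $X(S)\le240$ with probability at least $1/2$.*

*Proof.* Being a post is an increasing event, and being the dual of a post is a decreasing one. By the Harris inequality and Strassen's coupling theorem [16], we can couple $A$ with a word $\underline A\le A$ such that $\underline A^*$ has the law of $A$. Do the same independently for $A'$, and put $\underline S=\underline AB\underline A'$. Then $\underline S^*$ has the law of $S$, so it suffices to prove

$$X(S)\,X(\underline S^*)\le240^2.\tag{6}$$

By duality, $X(\underline S^*)=\sum_dQ'(d)$. Here $Q'(d)$ is the probability under $\phi^0_{\underline S}$, given that both holes are open, that they are connected. Choose residues $d,d'$ modulo 60 such that

$$X(S)\le60\sum_jQ_S(d+60j),\qquad X(\underline S^*)\le60\sum_jQ'(d'+60j).$$

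*An auxiliary strip.* The *zone* at $i$ is the range of heights $[(i-5)\tau,(i+6)\tau)$. Choose $e\in\{15,45\}$ such that $e+d'$ is at distance at least 15 from $d$ modulo 60. With period 60, place:

- on the left, *off zones* at $0$ and *on zones* at $e$;
- on the right, *off zones* at $d$ and *on zones* at $e+d'$.

On each side the zones are disjoint. Use the weights of $S$, except that $A$ is replaced by $\underline A$ in the left off zones, and $A'$ by $\underline A'$ in the right off zones. Merge the boundary vertices of each on zone into a single marked vertex, $s_j$ on the left and $r_j$ on the right.

Apply Proposition 2 to $N$ periods and let $N\to\infty$. This gives $\chi\chi^*\le1$ for the infinite strip.

*Lower bound on $\chi$.* Take the hole at the centre of a left on zone. The post $A$ consists of the core $C$ followed by one more member $F$ of $\mathcal F$.

By Lemma 3, the two windows of $A$ just above and just below the hole have open horizontal crossings, except with probability $2\mu^m$. By Eq. (5), $F$ contains a wall spanning these windows and the hole, except with probability $72(m+1)\mu$. Thus, whatever happens outside the zone, with probability at least $1/2$ an open arc surrounds the hole and has both ends on the marked vertex. The same holds in a right on zone.

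Condition on the innermost such arcs in one left and one right on zone. Their interiors may be contracted. All weights are at least those of $\underline S$, so the measure outside the arcs dominates $\phi^0_{\underline S}$ conditioned on open holes. The arcs are therefore connected with probability at least $Q'(d'+60j)$. Summing over $j$ gives $\chi\ge X(\underline S^*)/240$.

*Lower bound on $\chi^*$.* In an off zone the weights form the dual of a post. By the dual argument, with probability at least $1/2$ a dual arc surrounds the hole and has both ends in the gap.

Condition on the innermost dual arcs and delete their interiors. All weights are at most those of $S$, and the sides are only partly wired. So $\phi^{\rm join}$ outside the arcs is dominated by $\phi^1_S$ conditioned on closed holes. This gives $\chi^*\ge X(S)/240$.

Equation (6) follows from the two bounds and $\chi\chi^*\le1$. ∎

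### C. Chains of ordered regions

Fix $z\ge1$ and integers $m,k$, and put $a=3z+8$. For large $\ell$, Lemma 4 provides a family with

$$\ell^{-2a}\le\mu^m\le\ell^{-a},\qquad nt\le\ln^6\ell.\tag{7}$$

In particular $\nu\le\ell^{-3z-7}$. Below, $c$ denotes constants that do not depend on $\ell$.

A *unit* is a word $S=ABA'$ of length at most $\ell$, such that $A$ and $A'$ are posts, $X(S)\le240$ and $\xi(S^*)\le\ell^z$. These conditions are increasing. Each unit begins and ends with a core.

**Lemma 6.** *For large $\ell$, the concatenations of $k$ units with a given total length form an ordered family with $\mu'=\mu^{(2k-1)m}$.*

*Proof.* Put $T=\tau\lceil\ell^{z+2}/\tau\rceil$ and $t'=8kT$. Bad indices now refer to the end cores of the units, with time unit $\tau$. Two consecutive cores either bound a unit or are adjacent. In both cases, the word running from the first to the second has $X\le240$.

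**Property (V).** Let $W$ consist of at most $2k$ units, and condition on the edges outside $W\times[-\tau,T+2\tau)$. Except with probability $cT\nu$, no core has a bad index in $[0,T/\tau)$. Every core then contains a wall, and no core contains a dual vertical crossing.

A dual vertical crossing of $W\times[0,T)$ must therefore lie between the walls of two consecutive cores. If these cores are adjacent, this has probability at most $\nu$. If they bound a unit, condition on its leftmost and rightmost walls. Equation (3) then bounds the probability by $qe^{-\ell}$.

The total is at most $\nu^{1/2}$. The height $t'$ contains $4k$ disjoint boxes of this kind, so (V) holds with $\nu^{2k}\le\mu'$.

**Property (H).** Let the cores be $C_1,\dots,C_{2k}$, and suppose that a dual path crosses the chain within the heights $[0,2t')$. By Eq. (5), each $C_j$ has a bad index $i_j$ with $0\le i_j\tau<2t'$.

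Consider the $J=3t'/\tau$ indices covering the heights $[-t'/2,5t'/2)$. Call $C_j$ *irregular* if one of them is bad and differs from $i_j$ by at least 4. An irregular core has two bad indices with disjoint buffers.

In a regular core, take the hole centred at $i_j$. It contains the buffer of $i_j$. By Eq. (5), there is a wall from the hole up to height $5t'/2$, and another down to $-t'/2$. So the dual path must pass through the hole.

If $C_j$ and $C_{j+1}$ are both regular, the following event $E_j$ therefore occurs: a dual path joins their holes, between their walls and within the heights $[0,2t')$.

Let $S_j$ be the word from $C_j$ to $C_{j+1}$. Condition on the leftmost walls of $C_j$, the rightmost walls of $C_{j+1}$, the two holes, and all edges outside the region between them. We claim that the conditional probability of $E_j$ is at most

$$4q^3\,Q_{S_j}(i_{j+1}-i_j).\tag{8}$$

Wiring the four walls together costs a factor at most $q^3$. The resulting measure dominates the measure on $S_j\times[-t'/2,5t'/2)$ with wired sides, free top and bottom, and closed holes.

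In the latter measure, look at the top and bottom slabs of height $t'/4$. Each has an open horizontal crossing with probability at least $1/2$, whatever happens outside it. This follows from Eq. (3) for a unit and from (V) for adjacent cores. So requiring both crossings costs a factor at most 4. Given the outermost crossings, the measure between them dominates $\phi^1_{S_j}$ with closed holes. This proves Eq. (8).

The conditioning just used determines all the selected bad events, the existence of all the walls, and every $E_{j'}$ with $j'<j$. Indeed, the path in $E_{j-1}$ stays to the left of the leftmost walls of $C_j$. We can therefore apply Eq. (8) successively, starting from the largest $j$.

If $r$ cores are irregular, the remaining bad events have disjoint buffers, and their joint probability is at most $(2\nu)^{2k+r}$. Now sum over the indices:

- Each irregular core has two free indices, which give $J^2$.
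- The regular cores form at most $r+1$ runs, and each run has one free index, which gives $J$.
- Within a run, each difference $i_{j+1}-i_j$ gives at most $4q^3X(S_j)\le960\,q^3$.

Since $\nu J^3\le1$, the probability of the crossing is at most

$$c\sum_{r=0}^{2k}\nu^{2k+r}J^{3r+1}\le cJ\nu^{2k}\le\ell^{z+3}\mu^{2km}\le\mu'.\qquad∎$$

### D. Proof of Theorem 1

We first show that $\mathcal P(\xi_\ell\le\ell^z)\to0$ for every $z\ge1$. Suppose instead that

$$\mathcal P(\xi_\ell\le\ell^z)\ge\eta>0\tag{9}$$

for infinitely many $\ell$, and let $\ell\to\infty$ along this sequence.

Put $p=p_*+1/(16a)$. Choose $m$ and $k$ so large that

$$p'=\frac{2k(1+1/m)\,p-(k-1)/(4a)}{2k-1}<p_*.\tag{10}$$

This is possible because the fraction tends to $p-1/(8a)$. Take a family of price at most $p$ satisfying Eq. (7). Divide the layers into *slots* of length $(m+1)n$. A slot is a post with probability

$$\rho=\mathcal P(\mathcal F)^{m+1}\ge\mu^{p(m+1)}.$$

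*Posts are rare.* By Eq. (5), a core contains a wall of height $\lfloor1/(4\nu)\rfloor\tau$ with probability at least $1/2$. By Eq. (2), its correlation length then exceeds $\ell^z$. If $\rho\ge\ell^{-3/4}$, a word of length $\ell$ would contain a post with probability tending to one, against Eq. (9). Hence $\rho\le\ell^{-3/4}$.

*Probability of a unit.* Consider a word $S$ of $b+2$ slots, with $1\le b\le\sqrt\ell$. Its length is at most $\ell$.

By Lemma 5, with probability at least $\rho^2/2$ its end slots are posts and $X(S)\le240$. By Eq. (9) and self-duality, $\xi(S^*)\le\ell^z$ with probability at least $\eta$. Both events are increasing, so $S$ is a unit with probability at least $\eta\rho^2/2$.

The probability that both end slots and some inner slot are posts is at most $\rho^3\sqrt\ell=o(\rho^2)$. So with probability at least $\eta\rho^2/4$, the word $S$ is a unit with no post among its inner slots.

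*Probability of a chain.* Concatenate $k$ such units. Their lengths can be read off from the positions of the posts, so different choices of lengths give disjoint events. There are $\lfloor\sqrt\ell\rfloor^k$ choices and at most $k\sqrt\ell$ total lengths. For some total length, the family $\mathcal F'$ of Lemma 6 therefore satisfies

$$\mathcal P(\mathcal F')\ge\frac1{k\sqrt\ell}\left(\frac{\lfloor\sqrt\ell\rfloor\,\eta\rho^2}4\right)^{k}.$$

Put $M=m\ln(1/\mu)$, so that $M\le2a\ln\ell$ by Eq. (7). Then

$$\ln\frac1{\mathcal P(\mathcal F')}\le\left[2k\Big(1+\frac1m\Big)p-\frac{k-1}{4a}\right]M+O(1),\qquad\ln\frac1{\mu'}=(2k-1)M.$$

The price of $\mathcal F'$ is at most $p'+o(1)$, while $\mu'\to0$. By Eq. (10), this contradicts the definition of $p_*$. So Eq. (9) is false.

Finally, take $\ell=\lceil L^{\varepsilon/2}\rceil$. For large $L$ we have just shown that $\mathcal P(\xi_\ell\le L^z)\le1/e$. The strip contains $\lfloor L/\ell\rfloor$ independent words of length $\ell$, and $\xi_L$ is at least the correlation length of each. This gives the stated bound. The Borel–Cantelli lemma gives the almost sure limit. ∎

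## V. Correlation functions

A long correlation length does not by itself bound the autocorrelation from below, because the slow mode could carry a small weight. On a cylinder this difficulty can be removed.

Consider the free strip $S$ closed into a cylinder of circumference $N$. Let $\mathsf T$ be its transfer matrix, which is positive definite, and let $\lambda_0$ be the largest eigenvalue. Let $Z_{\rm nw}$ be the total weight of the configurations in which no cluster winds around the cylinder.

**Lemma 7.** $\ Z_{\rm nw}\le\lambda_0^N$.

The proof adapts the lifting of cluster explorations used for percolation [17]. For the full partition function the inequality is reversed; see Ref. [18] for general covers.

*Proof.* Let $G$ be a finite graph whose oriented edges carry integer winding increments. Let $\phi^{\rm nw}_G$ be its random-cluster measure, conditioned to have no open cycle of nonzero winding. Fix a root $o$. Let $\tilde G_o$ be the unrolled graph, with all copies of $o$ deleted except one, $\tilde o$.

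For an edge $e$ at $o$, with lift $\tilde e$ at $\tilde o$, we claim that

$$\phi^{\rm nw}_G(e\text{ open})\le\phi^0_{\tilde G_o}(\tilde e\text{ open}).\tag{11}$$

We use induction on the number of edges. Loops are immediate. Otherwise, let $h$ be the probability under $\phi^{\rm nw}_{G-e}$ that the ends of $e$ are joined by a path with the same winding as $e$. Let $\tilde h$ be the probability that the ends of $\tilde e$ are joined in $\tilde G_o-\tilde e$. The odds that $e$ is open are at most $v_e[h+(1-h)/q]$. The odds that $\tilde e$ is open equal the same expression with $\tilde h$. So it suffices to show $h\le\tilde h$.

Explore the cluster of $o$ in $G-e$ one edge at a time. Contract open edges into the root and delete closed ones. At each step, reveal also the lift of the current edge that is attached to the lifted root. If $G'$ is the current graph, the conditional measure downstairs is $\phi_{G'}^{\rm nw}$, and the one upstairs dominates $\phi^0_{\tilde G'_o}$. By the induction hypothesis, the explorations can be coupled so that each open edge has an open lift. Hence $h\le\tilde h$, and Eq. (11) holds.

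In particular, each edge of the cylinder is open under $\phi^{\rm nw}$ with probability at most that of its lift under $\phi^0_S$. Multiply all weights by $u\in[0,1]$. The derivative of $\ln(Z_{\rm nw}/\lambda_0^N)$ with respect to $\ln u$ is the sum of the differences of these probabilities, so it is nonpositive. The ratio equals 1 at $u=0$. ∎

*Proof of Theorem 2.* Let $\Pi$ shift all colours cyclically. A winding cluster has no colouring compatible with this twist, so $Z_{\rm nw}=\operatorname{Tr}\Pi\mathsf T^N$.

The spin correlation decays with the eigenvalue $\lambda_0e^{-1/\xi(S)}$. Its eigenspace contains the $(q-1)$-dimensional representation of the colour permutations, on which $1-\Pi$ has trace $q$. All other eigenvectors contribute nonnegatively to $\operatorname{Tr}(1-\Pi)\mathsf T^N$. The winding configurations thus have weight at least $q\lambda_0^Ne^{-N/\xi}$. By Lemma 7, some cluster winds with probability at least $1/3$ whenever $\xi(S)\ge N$.

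A winding cluster joins row $0$ to row $N/2$. Put $g_{ll'}=\phi((l,0)\leftrightarrow(l',N/2))$. Since $\mathsf T$ is positive, the matrix $(g_{ll'})$ is positive semidefinite. Therefore

$$\tfrac13\le\sum_{l,l'}g_{ll'}\le|S|\sum_lg_{ll}.$$

Take $|S|=L=\lceil N^{\varepsilon/3}\rceil$. By Theorem 1, $\xi(S)\ge N$ with probability at least $1/2$ for large $N$. The measure on the infinite cylinder dominates that of the free strip, and the disorder is stationary. Hence $G_N\ge(1-1/q)/(6L^2)\ge N^{-\varepsilon}$. ∎

## VI. Conclusions

The self-dual layered Potts model has an infinite dynamical exponent for every integer $q\ge2$ and every nonzero disorder. This covers all the values of $q$ and $K_1/K_2$ simulated in Ref. [6], including the weakly disordered cases where crossover effects obscured the data. The average autocorrelation on a cylinder decays more slowly than any power, in agreement with the logarithmic law observed there.

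The condition $q\ge2$ enters Theorem 1 only through Proposition 2, which fails for $q<2$. This is the same threshold that the decimation rules suggest [8,9], obtained here from an exact inequality.

The conjecture of Senthil and Majumdar says more than we have proved. The values of $x_b$ and $x_1$, and the law $\ln\xi_L\sim\sqrt L$, are not established here. What is established is that any critical behaviour other than Fisher's would also need infinite anisotropy.
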